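\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{theo}[propo]{Theorem}

\newcommand{\GG}{{\mathbf G}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\TT}{{\mathbf T}}
\newcommand{\LL}{{\mathbf L}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\NN}{{\mathbf N}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Ad}{{\mathbb A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\hO}{\widehat O}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\eu}{\chi^{(2)}}
\newcommand{\sgn}{\mathop{\rm sgn}\nolimits}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\Pic}{\mathop{\rm Pic}\nolimits}
\newcommand{\mass}{\mathop{\rm mass}\nolimits}
\newcommand{\med}{\medskip}

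\title{On the number of local systems with a Steinberg component\\ on a curve over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract} Deligne conjectured that the number of irreducible local systems on a curve that have given ramification and are fixed by a power of Frobenius has the form of a Lefschetz number. We prove this in every rank for tame ramification, provided the monodromy at one rational point is indecomposable. We also prove an analog for the cuspidal representations of every split simply connected almost simple group.

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve over the field $F_q$, with function field $K$, and let $\overline X=X\otimes\overline F_q$. Fix a finite set $\Sigma$ of closed points. At each geometric point $x$ of $\Sigma$ fix an $n$-dimensional $l$-adic representation $R_x$ of the inertia group, so that the family $R=(R_x)$ is stable under Frobenius. Then Frobenius permutes the irreducible local systems on $\overline X\setminus\overline\Sigma$ with local monodromies $R_x$. Let $N_R(m)$ be the number of fixed points of its $m$-th power.

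A function of $m\geq1$ is called a {\it Lefschetz function} if it is a finite sum $\sum n_i\beta_i^m$ with $n_i\in\ZZ$ and $\beta_i\in\CC^\times$. Deligne \cite[Conjecture 2.15]{D} conjectured that $N_R$ is such a function.

\begin{theo}\label{t1} Let $n\geq 2$. Suppose that every $R_x$ is tame, and that $R_x$ is indecomposable for some $F_q$-rational point $x$ of $\Sigma$. Then $N_R$ is a Lefschetz function.
\end{theo}

The eigenvalues and the Jordan forms at the other points are arbitrary. For other groups we count automorphic representations.

\begin{theo}\label{t2} Let $\GG$ be a split, simply connected, almost simple group over $F_q$, and let $S$ be a non-empty finite set of places of $K$. Let $N_{\GG,S}(m)$ be the sum of the multiplicities of the cuspidal automorphic representations of $\GG$ over $KF_{q^m}$ that are Steinberg at the places above $S$ and unramified elsewhere. Then $N_{\GG,S}$ is a Lefschetz function.

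Moreover, each $\beta_i$ is a product of a root of unity, an integral power of $q$ and eigenvalues of Frobenius on $H^1(\overline X)$.
\end{theo}

Neither theorem restricts the characteristic, the size of the field or the genus.

The conjecture grew out of Drinfeld's computation \cite{Dr} for $n=2$ and $\Sigma=\emptyset$. Deligne and Flicker \cite{DF} treated any $n$ when all $R_x$ are principal unipotent and $\Sigma$ has at least two closed points. Flicker \cite{Fl} treated a single such point for $n=2$. Yu settled the unramified case \cite{Y1}, the tame case of rank 2 \cite{Y2} and the case of generic semisimple tame monodromy \cite{Y3}. As far as we know, for $n\geq3$ Theorem \ref{t1} is new even when $\Sigma$ is a single point.

For general $\GG$, Gross \cite{G2} and Gross and Pollack \cite{GP} expressed the semisimple terms of the trace formula through values of $L$-functions. Fukayama \cite{Fu} took the required trace formula over $K$ as a hypothesis, and studied its behaviour under extension of $F_q$ for some special linear and symplectic groups. Theorem \ref{t2} is unconditional. We do not prove the conjecture for the remaining families $R$, nor Deligne's further predictions on the cohomological meaning of $N_R$.

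\med
Our method comes from Zalesski \cite{Z}. To restrict the Steinberg character of a finite orthogonal group to a smaller orthogonal group $G$, he uses the fact that the restriction vanishes off the semisimple elements. It therefore equals $St_G\cdot\om_G$, where $\om_G$ is its Curtis dual. He then shows that $\om_G$ factorizes, and computes with it on the maximal tori.

We apply this to the Steinberg module of the infinite group $\GG(K)$, restricted to arithmetic subgroups. Again only semisimple elements contribute, and they come from the finite group $G=\GG(F_q)$. In the next theorem $e(\GG,\rho)$ is the Euler characteristic of the $S$-arithmetic subgroups with coefficients in $\rho$, and $\om_G$ is an explicit class function on $G$; see Notation.

\begin{theo}\label{t3} Let $\GG$ be split reductive with simply connected derived group, and let $\rho$ be a finite-dimensional complex representation of $\GG(\hO)$ with open kernel. Then
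\begin{equation}\label{e1}
\sum_{J\subseteq\Pi}(-1)^{|J|}\,e(\LL_J,\rho_J)=(St_G\cdot\om_G\cdot\rho|_G,\,1_G).
\end{equation}
Consequently,
\begin{equation}\label{e2}
e(\GG,\rho)=\sum_{J\subseteq\Pi}(-1)^{|J|}\,(St_{L_J}\cdot\om_{L_J}\cdot\rho_J|_{L_J},\,1_{L_J}).
\end{equation}
\end{theo}

Together with Lemma \ref{har}, this counts the cusp forms with a Steinberg component at every level, tame or wild. The proof does not use Arthur's trace formula. It extends Serre's treatment of $SL_2$ in \cite[II.2.9]{S2}, using the posets of Brown and Quillen \cite{Q} and Brown's expansion of Euler characteristics over torsion elements \cite{Br}.

The counterpart of the multiplication theorem of \cite{Z} has one factor for each Frobenius eigenvalue $\al_j$ of the open curve $X\setminus S$.

\begin{theo}\label{t4} For $\al\in\CC$ set $\eta_\al=|W|^{-1}\sum_{w\in W}\det(1-\al w)\,R_{\TT_w,1}$. Then $\om_G$ coincides with $\eta_{\al_1}\cdots\eta_{\al_k}$ at the semisimple elements of $G$.
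\end{theo}

{\bf Notation}. The characteristic of $F_q$ is $p$, and $F$ denotes Frobenius. We fix $l\neq p$ and identify $\overline{\mathbb Q}_l$ with $\CC$. The set $S$ is finite and non-empty, and $U=X\setminus S={\rm Spec}\,O$. We put $\hO=\prod_{v\notin S}O_v$, and write $\Ad$ for the adeles and $\Ad^S$ for the adeles outside $S$. Let $\al_1,\ldots,\al_k$ be the eigenvalues of $F$ on $H^1_c(\overline U)$. They are the eigenvalues on $H^1(\overline X)$ and on the permutation module of $S(\overline F_q)$, with one eigenvalue 1 removed.

Algebraic groups are in bold type, and $H=\HH(F_q)$. For a connected reductive $\HH$, let $a(\HH)$ be the dimension of its maximal split central torus, and let $\ep_\HH$ be $-1$ raised to the $F_q$-rank. Take an $F$-stable maximal torus of an $F$-stable Borel subgroup, and let $V$ be its character group tensored with $\CC$. Then $F$ acts on $V$ as $qF_0$, with $F_0$ of finite order. Let $V_d$ be the space of indecomposable Weyl group invariants of degree $d$ in the symmetric algebra of $V$. The {\it motive} \cite{G1} of $\HH$ is $M_\HH=\oplus V_d$, where $F$ acts on $V_d$ as $q^{d-1}F_0$. The order formula \cite[\S 2.9]{C} reads
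\begin{equation}\label{e3}
\det(1-qF\,|\,M_\HH)=\ep_\HH|H|_{p'}.
\end{equation}

Throughout, $\GG$ is as in Theorem \ref{t3}, so centralizers of semisimple elements are connected. It has Weyl group $W$, acting on $V$, and a set $\Pi$ of simple roots, with $r=|\Pi|$. The standard parabolic subgroups are $\PP_J=\LL_J\NN_J$ for $J\subseteq \Pi$. Each $\LL_J$ satisfies the same hypotheses as $\GG$. For the Steinberg character $St_G$ and the Deligne--Lusztig characters $R_{\TT,\theta}$ see \cite{C}. If $g\in G$ has semisimple part $s$, we set
$$\om_G(g)=\prod_{j=1}^k\det(1-\al_jF\,|\,M_{C_\GG(s)}).$$
By \cite[Lemma 4.2]{Z}, this is the Curtis dual of $St_G\cdot\om_G$.

The group $\GG(K)$ has finitely many orbits on $\cX=\GG(\Ad^S)/\GG(\hO)$. The stabilizer $\Gamma_x$ of $x=h\GG(\hO)$ acts on $\rho$ through $g\mapsto h^{-1}gh$. Summing over representatives of the orbits, we set
$$e(\GG,\rho)=\sum_x\sum_i(-1)^i\dim H_i(\Gamma_x,\rho).$$
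This is finite by Lemma \ref{fin}, and extends additively to virtual representations. We write $\rho_J$ for the coinvariants of $\NN_J(\hO)$ in $\rho$, and view $G$ as the group of constants in $\GG(\hO)$.

\section{Some properties of arithmetic groups}

\begin{lemma}\label{har} Let $\GG$ be almost simple, or let $\GG=GL_n$ with $n\geq2$ and $|S|=1$. Then $H_i(\Gamma_x,\rho)=0$ for $i\neq0,\,r|S|$, and
$$\sum_x\dim H_{r|S|}(\Gamma_x,\rho)=\sum_\pi m(\pi)\dim(\pi^S\otimes\rho)^{\GG(\hO)}<\infty .$$
Here $\pi$ runs over the cuspidal representations that are Steinberg at every $v\in S$, $m(\pi)$ is the multiplicity, and $\pi^S=\otimes_{v\notin S}\pi_v$.
\end{lemma}
Proof. For congruence subgroups and trivial coefficients this is Harder's theorem \cite{H3}. The isomorphism in top degree regards a cycle as a compactly supported harmonic function on chambers, so it is equivariant. We may therefore pass to a normal congruence subgroup acting trivially on $\rho$, and then take coinvariants. For $GL_n$ note that $\Gamma_x\cap SL_n(K)$ has finite index in $\Gamma_x$.

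\begin{lemma}\label{fin} The space $H_*(\Gamma_x,\rho)$ is finite-dimensional. If $|S|\geq2$ and $a(\GG)>0$ then $e(\GG,\rho)=0$.
\end{lemma}
Proof. The group $\Gamma_x$ has a normal subgroup $Z\times\Gamma_1$ of finite index that acts trivially on $\rho$. Here $Z$ is central and free abelian of rank $a(\GG)(|S|-1)$, and $\Gamma_1$ is a product of congruence subgroups of the almost simple factors. So $H_*(\Gamma_x,\rho)=\Lambda^*(Z\otimes\CC)\otimes(H_*(\Gamma_1,\CC)\otimes\rho)_{\Gamma_x}$. Both claims now follow from Lemma \ref{har}.

\med
Let $\Delta$ be the Tits building of $\GG$ over $K$. Its simplices are the proper parabolic $K$-subgroups $\PP$, and $\NN_\PP$ denotes the unipotent radical. We call a subgroup of $\GG(K)$ unipotent if all its elements are unipotent. Such a group is nilpotent of finite exponent, and hence locally finite.

\begin{lemma}\label{con} Let $Q\neq1$ be a unipotent subgroup of $\GG(K)$, normalized by $g\in\GG(K)$. Then the fixed complex $\Delta^{Q\langle g\rangle}$ is contractible.
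\end{lemma}
Proof. We have $[K:K^p]=p$, and the derived group of $\GG$ is simply connected. By Gille's theorem \cite{Gi}, $Q\subset\NN_\PP$ for some parabolic $K$-subgroup $\PP$. By Borel and Tits \cite{BT}, one can then choose $\PP$ to contain the normalizer of $Q$ in $\GG(K)$. So $\PP\in\Delta^{Q\langle g\rangle}$. A parabolic subgroup opposite to $\PP$ meets $\NN_\PP$ trivially, and so is not fixed by $Q$. A convex subcomplex in which some simplex has no opposite is contractible \cite[\S 2]{S3}.

\med
For the next lemma assume that $a(\GG)=0$ or $|S|=1$, and fix $\Gamma=\Gamma_x$. Let $\cB$ be the barycentric subdivision of the product of the reduced Bruhat--Tits buildings of the groups $\GG(K_v)$, $v\in S$. The stabilizers $\Gamma_\sigma$ of simplices are finite. By reduction theory \cite{H1}, the sum of $1/|\Gamma_\sigma|$ over the orbits converges.

Let $\Gamma'$ be the kernel of the reduction of $\Gamma$ at some place outside $S$. It is normal of finite index, and its finite subgroups are $p$-groups. Let $\cB_0$ be the subcomplex formed by the simplices with $\Gamma'_\sigma\neq1$. Outside $\cB_0$ we have $|\Gamma_\sigma|\leq|\Gamma:\Gamma'|$. So {\it $\Gamma$ has only finitely many orbits on the simplices outside $\cB_0$}.

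\begin{lemma}\label{cmp} The complexes $\cB_0$ and $\Delta$ are joined by a chain of $\Gamma$-equivariant maps, each of which induces a homotopy equivalence on the fixed points of every $g\in\Gamma$ of finite order.
\end{lemma}
Proof. We regard a complex as the poset of its simplices and use the criteria of \cite[\S 1]{Q}. Let $\cU$ be the poset of non-trivial unipotent subgroups of $\Gamma'$, and $\cU_f$ the subposet of the finite ones. Let ${\mathcal Z}\subset\cU\times\Delta$ be the closed subset of the pairs $(Q,\PP)$ with $Q\subset\PP$. Consider the maps
$$\cB_0\longrightarrow\cU_f\longrightarrow\cU\longleftarrow{\mathcal Z}\longrightarrow\Delta,$$
the first being the order reversing map $\sigma\mapsto\Gamma'_\sigma$. It suffices to show that their fibres, in the sense of \cite{Q}, are contractible on the $g$-fixed subposets.

For the first map the fibre over $Q$ is $\cB^{Q\langle g\rangle}$. It is non-empty and convex, as $Q\langle g\rangle$ is finite. For the second map it is the poset of non-trivial finite $g$-stable subgroups of $Q$, which is non-empty and directed. For the third it is $\Delta^{Q\langle g\rangle}$, and Lemma \ref{con} applies. For the last map the fibre over $\PP$ consists of the $g$-stable $Q\in\cU$ contained in $\PP$. It contains the infinite group $Q_0=\Gamma'\cap\NN_\PP$, and the inclusions $Q\subseteq QQ_0\supseteq Q_0$ contract it.

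\med
We shall need $L^2$-Euler characteristics. If a group $C$ acts on a pair of complexes $(Y,Y_0)$, let $\eu(Y,Y_0;C)$ be the alternating sum of the $L^2$-Betti numbers of $EC\times(Y,Y_0)$. For a point we write $\eu(C)$. The following facts are in \cite[Chapters 6 and 7]{Lk}.

\med
(a) $\eu$ is additive for pairs. It is preserved by equivariant maps that are homotopy equivalences.

(b) If the cells outside $Y_0$ have finite stabilizers and $\sum1/|C_\sigma|<\infty$, the sum being over the orbits, then $\eu(Y,Y_0;C)=\sum(-1)^{\dim\sigma}/|C_\sigma|$.

(c) (Cheeger and Gromov) All $L^2$-Betti numbers of a group with an infinite amenable normal subgroup vanish. If every cell outside $Y_0$ has such a stabilizer then $\eu(Y,Y_0;C)=0$.

(d) Passing to a subgroup of finite index $t$, or to the quotient by a normal subgroup of order $t$, multiplies $\eu(C)$ by $t$.

\section{Centralizers and their masses}

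For a connected reductive group $\HH$ over $F_q$, set
$$\mass(\HH)=\sum_{E}\eu(\Aut E),\qquad L_U(\HH)=\frac{\prod_j\det(1-\al_jF\,|\,M_\HH)}{\det(1-qF\,|\,M_\HH)},$$
where $E$ runs over the isomorphism classes of $\HH$-torsors on $U$. Thus $L_U(\HH)$ is the value at $0$ of the $L$-function of $M_\HH$ without the factors at $S$. The main case of the next proposition is a computation of Gross \cite{G1,G2}.

\begin{propo}\label{mas} $\mass(\HH)=(-1)^{a(\HH)}L_U(\HH)$.
\end{propo}
Proof. Suppose first that $|S|=1$, and let ${\mathbf A}$ be the maximal split central torus. The Brauer group of $U$ is trivial, so every $\HH/{\mathbf A}$-torsor $E'$ lifts to an $\HH$-torsor $E$. There is an exact sequence
$$1\rightarrow{\mathbf A}(O)\rightarrow\Aut E\rightarrow\Aut E'\rightarrow H^1(U,{\mathbf A}),$$
and the classes of lifts correspond to the cokernel of the last map. By (d),
$$\mass(\HH)=\Big(\frac{|\Pic U|}{q-1}\Big)^{a(\HH)}\mass(\HH/{\mathbf A}).$$
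As $|\Pic U|=\prod(1-\al_j)$, the fraction equals $-L_U(GL_1)$. So we may assume that $a(\HH)=0$ or $|S|\geq2$.

Let ${\mathbf Z}$ be the connected centre of $\HH$, and suppose that it is isotropic at some $v\in S$. Then $t=\sum_{v\in S}{\rm rk}_{K_v}{\mathbf Z}-a(\HH)$ is positive. By the unit theorem ${\mathbf Z}(O)$ has rank $t$, so $\mass(\HH)=0$ by (c). Also $t$ is the multiplicity of the eigenvalue 1 on $H^1_c(\overline U)\otimes V_1$, so $L_U(\HH)=0$.

We are left with the case where ${\mathbf Z}$ is anisotropic at every $v\in S$. Put $M=M_\HH$ and $F_v=F^{\deg v}$. Let $B$ and $B_v$ be the torsion subgroups of the coinvariants of $F$ and of $F_v$ in the algebraic fundamental group of $\HH$. For $v\in S$ these coinvariants are finite, so $B_v$ maps onto $B$. For $\xi\in H^1(K,\HH)$ let $\HH_\xi$ be the inner twist. Let $\mu_v$ be the Haar measure with $\mu_v(\HH(O_v))=1$. We transfer it to $\HH_\xi(K_v)$ by means of an invariant volume form defined over $F_q$. We use three known results.

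\med
(i) $H^1(K_v,\HH)\cong B_v$, and the image of $H^1(K,\HH)$ in $\oplus_vB_v$ is the kernel of the sum map to $B$. This is Kottwitz's sequence; for function fields see \cite{BK}.

(ii) The Tamagawa number is $\tau(\HH_\xi)=|B|/|\ker^1(K,\HH_\xi)|$, where $\ker^1$ is the set of locally trivial classes \cite[Theorem 1.1]{R}. This rests on Weil's conjecture, proved in \cite{GL}.

(iii) For $v\in S$, Serre's Euler--Poincar\'e measure \cite{S1} on $\HH_\xi(K_v)$ is
$$e_v(\xi)\,|B_v|^{-1}\det(1-F_v\,|\,M)\,\mu_v,$$
where $e_v(\xi)$ is the Kottwitz sign; see \cite[Theorem 1]{K2}, \cite[Theorem 5.5]{G1} and \cite{GG}. The sign is 1 where $\xi$ is trivial, and $\prod_ve_v(\xi)=1$ \cite{K1}.

\med
By Lang's theorem, the generic fibres of the torsors on $U$ are the classes $\xi$ that are trivial outside $S$. The torsors with a given $\xi$ correspond to $\HH_\xi(K)\backslash\HH(\Ad^S)/\HH(\hO)$. Each $\Aut E$ is a lattice in $\prod_{v\in S}\HH_\xi(K_v)$. By (b), applied to the product of the buildings, $\eu(\Aut E)$ is its covolume for the Euler--Poincar\'e measure. So $\xi$ contributes the volume of $\HH_\xi(K)\backslash\HH_\xi(\Ad)$ for the measure that is Euler--Poincar\'e at $S$ and $\mu_v$ elsewhere.

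Let $g_X$ be the genus, and let $L_X$ denote the value at 0 of the complete $L$-function. By the order formula, the Tamagawa measure is $q^{(1-g_X)\dim\HH}L_X(M^\vee(1))^{-1}\prod\mu_v$. By the functional equation this equals $L_X(M)^{-1}\prod\mu_v$. So, by (iii), the contribution of $\xi$ is
$$\tau(\HH_\xi)\,L_X(M)\prod_{v\in S}\frac{\det(1-F_v\,|\,M)}{|B_v|}=\frac{\tau(\HH_\xi)\,L_U(\HH)}{\prod_{v\in S}|B_v|}.$$
Exactly $|\ker^1(K,\HH_\xi)|$ classes have the same localizations as $\xi$, and by (ii) their Tamagawa numbers add up to $|B|$. By (i) there are $|B|^{-1}\prod_{v\in S}|B_v|$ possible families of localizations. The result follows.

\section{The Curtis dual and maximal tori}

{\bf Proof of Theorem} \ref{t4}. We have $St_G\cdot R_{\TT,1}=\ep_\GG\ep_\TT1_T^G$ \cite[7.5.4]{C}. The number of $F$-stable maximal tori of type $w$ is $|G|/(|T_w||C_W(w)|)$. Hence, for a semisimple $s\in G$ with centralizer $\HH$,
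$$St_G(s)\,\eta_\al(s)=\ep_\GG\sum_{\TT\subset\HH}\ep_\TT\det(1-\al F_\TT).$$
Here $\TT$ runs over all $F$-stable maximal tori of $\HH$, and $qF_\TT$ is the action of $F$ on the characters of $\TT$. Note that $\ep_\TT|T|=\det(1-qF_\TT)$. We now sort the tori by their type in $\HH$. With $W_\HH$ and $F_0$ referring to $\HH$, the sum becomes
$$\frac{|H|}{|W_\HH|}\sum_{w\in W_\HH}\frac{\det(1-\al wF_0)}{\det(1-qwF_0)}=|H|\cdot\frac{\det(1-\al F\,|\,M_\HH)}{\det(1-qF\,|\,M_\HH)}.$$
This equality is an identity of rational functions of $q$. It follows by taking the graded trace of $F_0$ in Solomon's theorem \cite{So}, which says that the invariant differential forms are freely generated by the basic invariants and their differentials.

By (\ref{e3}), we get $St_G(s)\eta_\al(s)=\ep_\GG\ep_\HH|H|_p\det(1-\al F|M_\HH)$. As $St_G(s)=\ep_\GG\ep_\HH|H|_p$, it follows that $\eta_\al(s)=\det(1-\al F|M_\HH)$, as required.

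\med
We record two expressions for an inner product with $St_G$. Let $f$ be a class function on $G$. As $\eta_0=1_G$, Frobenius reciprocity gives
\begin{equation}\label{e4}
(St_G\cdot f,1_G)=\frac1{|W|}\sum_{w\in W}\frac{\sgn(w)}{|T_w|}\sum_{t\in T_w}f(t);
\end{equation}
compare \cite[Proposition 6.1]{Z}. By (\ref{e3}), summing over the semisimple classes of $G$,
\begin{equation}\label{e5}
(St_G\cdot\om_G\cdot f,1_G)=\ep_\GG\sum_sL_U(C_\GG(s))f(s).
\end{equation}

\section{Character formula}

Assume that $a(\GG)=0$ or $|S|=1$, and let $\Gamma,\cB,\cB_0$ be as in Section 2. For $g\in\Gamma$ of finite order, with $C=C_\Gamma(g)$, set
$$c(g)=\sum_\sigma\frac{(-1)^{\dim\sigma}}{|C_\sigma|},$$
where $\sigma$ runs over the $C$-orbits of the simplices of $\cB^g$ outside $\cB_0$. The sum is finite, and it is empty for all but finitely many conjugacy classes. The function $c$ plays the part of the restricted Steinberg character.

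\begin{lemma}\label{val} $(1)$ If $p$ divides the order of $g$ then $c(g)=0$.

$(2)$ Otherwise $c(g)=(-1)^{a(\HH)-a(\GG)}\,\eu(C)$, where $\HH$ is the $K$-group $C_\GG(g)$.
\end{lemma}
Proof. By (b), $c(g)=\eu(\cB^g,\cB_0^g;C)$. The complex $\cB^g$ is contractible, and Lemma \ref{cmp} allows us to replace $\cB_0^g$ by $\Delta^g$.

(1) Apply Lemma \ref{con} to the Sylow $p$-subgroup of $\langle g\rangle$. It shows that $\Delta^g$, and hence $\cB_0^g$, is contractible. So $c(g)=0$ by (a).

(2) Let $\PP\in\Delta^g$. Then $\HH\cap\PP$ is a parabolic $K$-subgroup of $\HH$ with unipotent radical $\HH\cap\NN_\PP$. If $\HH\not\subset\PP$, then $C\cap\NN_\PP$ is an infinite nilpotent normal subgroup of the stabilizer $C\cap\PP$. By (c), such simplices can be discarded.

Now let $\HH\subset\PP$, and let ${\mathbf A}$ be the maximal split central torus of $\HH$. The Levi subgroup of $\PP$ that contains a given maximal $K$-torus of $\HH$ contains $\HH$. Its maximal split central torus therefore lies in ${\mathbf A}$, and so $C_\GG({\mathbf A})\subset\PP$. Thus the remaining simplices are the proper parabolic $K$-subgroups containing the Levi subgroup $C_\GG({\mathbf A})$. They form a sphere of dimension $a(\HH)-a(\GG)-1$, possibly empty, on which $C$ acts trivially. Hence
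$$c(g)=\eu(C)-\big(1-(-1)^{a(\HH)-a(\GG)}\big)\eu(C),$$
as claimed.

\med
{\bf Proof of Theorem} \ref{t3}. Suppose first that $|S|\geq2$ and $a(\GG)>0$. The left hand side of (\ref{e1}) vanishes by Lemma \ref{fin}. Some $\al_j$ equals 1, and $F$ fixes a non-zero vector in every $M_{C_\GG(s)}$, so $\om_G=0$ as well.

In the remaining cases, let $D$ be the sum over $x\in\GG(K)\backslash\cX$ of the Euler characteristics of the equivariant homology $H^{\Gamma_x}_*(\cB,\cB_0;\rho)$. We compute $D$ in two ways.

First, $\cB$ is contractible and $\cB_0$ can be replaced by $\Delta$. The simplex $\PP_J$ has dimension $r-|J|-1$. So $D=\sum_J(-1)^{r-|J|}D_J$, where $D_J$ is the sum of the Euler characteristics of $H_*(\Gamma_x\cap\PP_J,\rho)$ over $x\in\PP_J(K)\backslash\cX$. By the Iwasawa decomposition and strong approximation for $\NN_J$, this set equals $\LL_J(K)\backslash\LL_J(\Ad^S)/\LL_J(\hO)$.

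For $x=h\GG(\hO)$ with $h\in\LL_J(\Ad^S)$, the group $\Gamma_x\cap\PP_J$ is the semidirect product of $\Gamma_x\cap\LL_J$ and $\Gamma_x\cap\NN_J$. The latter is locally finite and dense in $h\NN_J(\hO)h^{-1}$. So its homology with coefficients in $\rho$ is $\rho_J$, in degree 0. It follows that $D_J=e(\LL_J,\rho_J)$. Thus $(-1)^rD$ is the left hand side of (\ref{e1}).

Secondly, the relative homology is computed by the finite-dimensional complex $C_*(\cB,\cB_0)\otimes_{\Gamma_x}\rho$. Its Euler characteristic is
$$\sum_\sigma\frac{(-1)^{\dim\sigma}}{|\Gamma_{x,\sigma}|}\sum_{g\in\Gamma_{x,\sigma}}{\rm tr}\,\rho(g)=\sum_gc(g)\,{\rm tr}\,\rho(g),$$
where $g$ on the right runs over the classes of elements of finite order in $\Gamma_x$. By Lemma \ref{val}(1), only the elements of order prime to $p$ contribute.

We have $H^1(K,\GG)=1$ by \cite{H2} and Hilbert's Theorem 90. So the pairs $(x,g)$, up to $\GG(K)$, are the $\GG$-torsors on $U$ with an automorphism of order prime to $p$. For $t$ prime to $p$, the scheme $\{y\in\GG:y^t=1\}$ is smooth and is a disjoint union of conjugacy classes. As $U$ is geometrically connected, $g$ determines one $F$-stable class. This class is $\GG/\HH$ with $\HH=C_\GG(s)$, for a semisimple $s\in G$ that is unique up to conjugacy in $G$.

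Therefore the pairs belonging to $s$ are exactly the $\HH$-torsors $E$ on $U$, and $C_{\Gamma_x}(g)=\Aut E$. The centralizer of $g$ is an inner form of $\HH$, so it has the same centre. The torsor $E$ is trivial over each $O_v$, $v\notin S$, by Lang's theorem and Hensel's lemma. So the image of $g$ in $\GG(\hO)$ is conjugate to $s$. By Lemma \ref{val}(2) and Proposition \ref{mas},
$$D=(-1)^{a(\GG)}\sum_sL_U(C_\GG(s))\,{\rm tr}\,\rho(s).$$
As $\ep_\GG=(-1)^{r+a(\GG)}$, formula (\ref{e1}) follows from (\ref{e5}). Applying it to every $\LL_J$ and using M\"obius inversion, we obtain (\ref{e2}).

\section{Extension of the constant field}

Let $Y$ be a variety over $F_q$. We call a sequence of functions $f_m:Y(F_{q^m})\rightarrow\CC$ {\it geometric} if it is an integral combination of the Frobenius trace functions of constructible Weil sheaves on $Y$. Geometric sequences are preserved by products, pull-backs and multiplication by $\beta^m$. By Grothendieck's trace formula they are also preserved by summation along the fibres of a morphism. In particular, $\sum_yf_m(y)$ is a Lefschetz function.

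Let $\HH$ be connected reductive over $F_q$, with Weyl group $W_\HH$, and let $\TT$ be an $F$-stable maximal torus of an $F$-stable Borel subgroup. Let $\cL$ be a Kummer local system on $\TT$, with stabilizer $W_\cL$. If $\delta\in W_\HH F^m$ fixes $\cL$, then $\cL$ defines a character of $\TT^\delta$, and so a Deligne--Lusztig character $R_{\delta,\cL}$ of $\HH(F_{q^m})$.

\begin{lemma}\label{geo} Let $\gamma\in W_\HH F$ fix $\cL$, and let $\phi$ be a generalized character of a finite quotient of $W_\cL\langle\gamma\rangle$. Then the sequence $|W_\cL|^{-1}\sum_{w\in W_\cL}\phi(w\gamma^m)R_{w\gamma^m,\cL}$ is geometric.
\end{lemma}
Proof. Let ${\mathcal K}$ be the complex on $\HH$ induced from $\cL$, without shift. It carries an action of $W_\cL$ and a Weil structure defined by $\gamma$. The trace function of $w\gamma^m$ on ${\mathcal K}$ is $R_{w\gamma^m,\cL}$; see \cite{Lu}, and \cite{La,Sh} for all $q$. If $\phi$ is afforded by a module $E$, the sequence is the trace function of $({\mathcal K}\otimes E)^{W_\cL}$. The general case follows by additivity.

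\begin{lemma}\label{div} Let $f_m$ be a geometric sequence on $\HH$. Suppose that the mean value $b(m)$ of $f_m$ on $\HH(F_{q^m})$ is an integer for every $m$. Then $b$ is a Lefschetz function.
\end{lemma}
Proof. We identify the ring of Lefschetz functions with the group ring $\ZZ[\CC^\times]$. By the order formula, $|\HH(F_{q^m})|=q^{m\dim\HH}B(m)$, where $B=\prod(1-[y_i])$ and $|y_i|<1$. So $A=Bb$ is a Lefschetz function.

The Hadamard quotient theorem \cite{vdP} says that a quotient of two linear recurrence sequences, all of whose values lie in a finitely generated subring of $\CC$, is a linear recurrence sequence. So $b(m)=\sum_im^ib_i(m)$ for large $m$, with $b_i\in\CC[\CC^\times]$. Then $Bb_0=A$, and $Bb_i=0$ for $i>0$.

For any abelian group $\Lambda$ and any $y\in\CC^\times$ of infinite order, multiplication by $1-[y]$ is injective on $\Lambda[\CC^\times]$, because supports are finite. The equality $Bb_0=A$ gives $b(m)=b_0(m)$ for all $m\geq1$. Taking $\Lambda=\CC/\ZZ$, we see that $b_0$ has integer coefficients.

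\med
Let $S'$ be a finite set of closed points of $U$, and let $\GG'$ be the Weil restriction of $\GG$ from $S'$ to $F_q$. Then $\GG'(F_{q^m})$ is the product of the groups of points of $\GG$ over the residue fields of the places of $KF_{q^m}$ above $S'$. So a generalized character $\rho_m$ of this group, after inflation, has an Euler characteristic $e_m(\GG,\rho_m)$ for the curve $U\otimes F_{q^m}$.

\begin{propo}\label{lef} If the sequence $\rho_m$ is geometric then $e_m(\GG,\rho_m)$ is a Lefschetz function.
\end{propo}
Proof. Let $b_J(m)$ be the inner product indexed by $J$ in (\ref{e2}), taken over $F_{q^m}$. It is an integer, by (\ref{e1}) for $\LL_J$. By Theorem \ref{t4}, it is the mean value on $\LL_J(F_{q^m})$ of
$$St\cdot\eta_{\al_1^m}\cdots\eta_{\al_k^m}\cdot(\rho_m)_J .$$
Apply Lemma \ref{geo} to $\LL_J$, with $\cL$ trivial. The sign character shows that $St$ is geometric. The exterior powers of $V$ show the same for $\eta_{\al^m}$, since $\det(1-\al^mw)=\sum_i(-1)^i\al^{im}\,{\rm tr}(w|\Lambda^iV)$. The last factor is obtained by averaging $\rho_m$ over the cosets of a unipotent radical of $\GG'$, whose order is a fixed power of $q^m$, and pulling back along the diagonal. So it is geometric too. Lemma \ref{div} now applies to $b_J$.

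\section{Cuspidal representations and local systems}

Let $\GG=GL_n$, and let $R$ be a tame Frobenius-stable family on $S'$. Consider irreducible generic representations $\pi_v$ of $GL_n$ at the places $v$ of $KF_{q^m}$ above $S'$. Let $\overline\pi$ be the character of $\GG'(F_{q^m})$ on the vectors of $\otimes\pi_v$ that are fixed by the first congruence subgroups.

\begin{lemma}\label{typ} There is a geometric sequence $\rho_m$ of generalized characters of $\GG'(F_{q^m})$ with the following property. The inner product $(\overline\pi\cdot\rho_m,1)$ equals $1$ if the Langlands parameters of the $\pi_v$ have local monodromy $R$, and equals $0$ otherwise.
\end{lemma}
Proof. Over $\overline F_q$ the group $\GG'$ has one factor $GL_n$ for each geometric point $x$ of $S'$. Call $b=(x,\theta)$ a block if $\theta$ is a character of tame inertia occurring in $R_x$. Let $n_b$ be its multiplicity, and let the partition $\lambda_b$ of $n_b$ give the sizes of the corresponding Jordan blocks. The characters $\theta$ have finite order. With their multiplicities they define a Kummer local system $\cL$ on the diagonal torus of $\GG'$, and $W_\cL=\prod_bS_{n_b}$. As $R$ is Frobenius-stable, some $\gamma\in W_{\GG'}F$ fixes $\cL$. We choose it to permute the blocks and preserve the order of the coordinates within them. Then $\lambda_b$ is constant on the $\gamma$-orbits.

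Let $o$ run over the orbits of $\gamma^m$ on the blocks, and let $\psi_o$ be a generalized character of $S_{n_o}$. For $w\in W_\cL$ let $w_o$ be the cycle product of the components of $w$ along $o$. Set
$$\chi[\psi]=\frac{\sgn(\gamma F^{-1})^m}{|W_\cL|}\sum_{w\in W_\cL}\Big(\prod_o\psi_o(w_o)\Big)R_{w\gamma^m,\cL}.$$
For irreducible $\psi_o$ these are the distinct irreducible characters in the Lusztig series of $\cL$ \cite{LS}. So $(\chi[\psi],\chi[\psi'])=\prod_o(\psi_o,\psi'_o)$.

We recall the description of $\overline\pi$; see \cite{SZ}. If some parameter is wild then $\overline\pi=0$. Otherwise $\overline\pi$ lies in the Lusztig series given by the semisimplified local monodromy. If this is the series of $\cL$ and the Jordan types are $\mu_o$, then $\overline\pi=\chi[\psi]$, where $\psi_o$ is induced from the sign character of the Young subgroup $S_{\mu_o}$. Indeed, a generic representation is parabolically induced from generalized Steinberg representations, one for each Jordan block, and taking fixed vectors turns parabolic induction into Harish-Chandra induction.

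These induced characters form a $\ZZ$-basis of the character ring of a symmetric group. Let $f_\lambda$ be the dual basis. Then $\chi_m=\chi[(f_{\lambda_o})]$ has inner product 1 with $\overline\pi$ if the local monodromy is $R$, and 0 otherwise. Let $\rho_m$ be the complex conjugate of $\chi_m$. It is given by the same formula with $\cL^{-1}$ in place of $\cL$.

Finally, choose a $\ZZ/2$-graded module $E_\lambda$ with supertrace $f_\lambda$. Let $\gamma$ act on $\otimes_bE_{\lambda_b}$ by permuting the factors with the sign rule, and multiply this action by $\sgn(\gamma F^{-1})$. The supertrace of $w\gamma^m$ is then $\sgn(\gamma F^{-1})^m\prod_of_{\lambda_o}(w_o)$ for every $m$. So $\rho_m$ is geometric by Lemma \ref{geo}.

\med
{\bf Proof of Theorem} \ref{t1}. Denote the given rational point by $\infty$. Then $R_\infty$ is a principal unipotent representation tensored with a character $\theta$. Being Frobenius-stable, $\theta$ corresponds to a character of $F_q^\times$. Enlarging $\Sigma$ by a point with trivial monodromy, we may assume that $S'=\Sigma\setminus\{\infty\}$ is non-empty. The character $\theta$ extends to the multiplicative group of the residue field of any $v\in S'$. So class field theory gives a tame local system of rank 1 on $X\setminus\{\infty,v\}$ with monodromy $\theta^{-1}$ at $\infty$. Tensoring with it commutes with Frobenius. Hence we may assume that $\theta=1$. Set $S=\{\infty\}$.

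A local system fixed by $F^m$ descends to a Weil sheaf over $F_{q^m}$, uniquely up to a constant twist. Conversely, an irreducible Weil sheaf with local monodromy $R$ is geometrically semisimple. As $R_\infty$ is indecomposable, it is geometrically irreducible. By Lafforgue's theorem \cite{L}, with its compatibility with the local correspondence, $N_R(m)$ counts the twist classes of cuspidal representations $\pi$ of $GL_n$ over $KF_{q^m}$ that have monodromy $R$ and are unramified outside $\Sigma$. The component $\pi_\infty$ is an unramified twist of the Steinberg representation. Since $\infty$ has degree 1, each class contains exactly one $\pi$ for which this twist is trivial.

Cuspidal representations of $GL_n$ have multiplicity 1 and generic local components. So Lemmas \ref{har} and \ref{typ} give
$$N_R(m)=(-1)^{n-1}\big(e_m(GL_n,\rho_m)-h_0(m)\big),$$
where $h_0(m)$ is the contribution of $H_0$. The first term is a Lefschetz function by Proposition \ref{lef}.

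Let $\HH\subset\GG'$ be the connected reductive subgroup of the elements whose components all have the same determinant. By strong approximation for $SL_n$, the orbits $x$ correspond to the elements of $\Pic(U\otimes F_{q^m})$, and each $\Gamma_x$ has image $\HH(F_{q^m})$ in $\GG'(F_{q^m})$. So $h_0(m)$ is $\prod_j(1-\al_j^m)$ times the mean value of $\rho_m$ on $\HH(F_{q^m})$. This mean value is an integer, and Lemma \ref{div} completes the proof.

\med
{\bf Proof of Theorem} \ref{t2}. Let $S_m$ be the set of places of $KF_{q^m}$ above $S$. By strong approximation there is a single orbit $x$, so Lemma \ref{har} gives
$$N_{\GG,S}(m)=(-1)^{r|S_m|}\big(e_m(\GG,1)-1\big).$$
The sign $(-1)^{|S_m|}$ is the determinant of $-F^m$ on the permutation module of $S(\overline F_q)$, so it has the form $\pm(\pm1)^m$. The first claim now follows from Proposition \ref{lef}.

For the second claim, apply (\ref{e4}) to $\LL_J$ over $F_{q^m}$, with $f=\om_{L_J}$. For $t\in T_w$, the value $f(t)$ is a polynomial in $q^m$ and the $\al_j^m$. It depends only on $w$ and on the set of roots that are trivial at $t$. Let ${\mathbf D}$ be the common kernel of a $w$-stable set of roots. The number of points of ${\mathbf D}$ fixed by $wF^m$ is a polynomial in $q^m$, coming from ${\mathbf D}^0$, times a periodic function of $m$, coming from ${\mathbf D}/{\mathbf D}^0$.

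By inclusion and exclusion, $|\LL_J(F_{q^m})|\,b_J(m)$ is therefore a polynomial in $q^m$ and the $\al_j^m$ with periodic coefficients. So all its $\beta_i$ have the stated form. As $|\LL_J(F_{q^m})|$ is a polynomial in $q^m$, those of $b_J$ lie in the same cosets of $q^{\ZZ}$. This proves the theorem.

\med
Examples. Put $P(t)=\prod_j(1-\al_jt)$.

\med
(1) Let $\GG=SL_2$, with $q$ odd. There are two central classes, $(q-3)/2$ split regular classes and $(q-1)/2$ non-split ones. By (\ref{e2}) and (\ref{e5}),
$$e(SL_2,1)=P(1)+\frac{2P(q)}{1-q^2}+\frac{(q-3)P(1)}{2(1-q)}+\frac{(q-1)P(-1)}{2(1+q)}.$$
Let $X$ be the projective line. If $S$ consists of one or two rational points, this equals 1 and there is no cusp form. For three rational points it equals 0, so $N_{\GG,S}=1$. This agrees with the existence of the Legendre family of elliptic curves.

\med
(2) For $GL_n$ we have $\eta_\al=(1-\al)\sum_{i=0}^{n-1}(-\al)^i\chi_{(n-i,1^i)}$, where the $\chi_\lambda$ are the unipotent characters. So, if $\Sigma$ is one rational point with principal unipotent monodromy, $N_R$ is expressed through the multiplicities of the Steinberg character in products of hook characters of the groups $GL_d(q^m)$, $d\leq n$. For $n=2$, with $h=P(1)$, we get
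$$N_R(1)=h-h^2+h\Big(\frac{P(q)}{q^2-1}+\frac{(q-2)h}{2(q-1)}-\frac{qP(-1)}{2(q+1)}\Big).$$
This vanishes in genus 0 and 1. In genus 1 it reflects the fact that two $2\times2$ matrices with unipotent commutator have a common eigenvector.

\end{document}
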